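\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=0.9in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newenvironment{claimproof}{\par\noindent\emph{Proof of Claim.}\ }{\hfill$\blacksquare$\par\medskip}
\newcommand{\on}{\operatorname}
\newcommand{\dlog}{\on{dlog}}
\newcommand{\ord}{\on{ord}}
\newcommand{\ini}{\on{in}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bC}{\mathbb C}
\newcommand{\bK}{\mathbb K}
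\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ve}{\varepsilon}

\title{Canonical foliation singularities are non-dicritical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a foliation with canonical singularities on a normal $\bQ$-Gorenstein variety is non-dicritical, in every dimension and every rank. On a klt variety, we characterize non-dicritical singularities by discrepancies. The main tool is that the orders of finitely many rational functions along the non-invariant divisors of any foliation fill a finite union of rational polyhedral cones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The birational geometry of foliations uses two kinds of conditions on singularities. Canonical singularities are defined by discrepancies, and they come from the minimal model program. Non-dicritical singularities are defined by the behavior of the leaves, and they are what one needs to construct separatrices and flips (see \cite{CC92,CS21}).

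The first condition is expected to imply the second. This is known on surfaces \cite{McQ08,Bru15}, in rank one (see \cite{MP13}), and in corank one on klt threefolds \cite[Theorem 11.3]{CS21}. The last result uses Cano's reduction of singularities \cite{Can04} and the foliated minimal model program. For related statements on algebraically integrable foliations, see \cite{AD13,CHLX}. Chang and Chen defined non-dicritical singularities in arbitrary rank (Definition~\ref{def_nd}) and proved the implication for toroidal foliations \cite[Theorem 1.6]{CC23}. For the present state of the theory of foliation singularities, we refer to \cite{CS26,BS26}.

In this paper, we prove the implication with no restriction on the dimension, the rank, or the local form of the foliation. We also obtain a converse.

\begin{theorem}[$=$ Theorem~\ref{main}]\label{intro_main}
Let $\cF$ be a foliation on a normal variety $X$ such that $K_X$ and $K_\cF$ are $\bQ$-Cartier. Then the following are equivalent:
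\begin{enumerate}
\item $a(E,\cF)>-1$ for every non-invariant divisor $E$ over $X$.
\item $\cF$ is non-dicritical, and $X$ is klt at the generic point of the center of every non-invariant divisor over $X$.
\end{enumerate}
Moreover, if $\cF$ is non-dicritical, then $a(E,\cF)=a(E,X)$ for every non-invariant divisor $E$ over $X$.
\end{theorem}

\begin{corollary}[$=$ Corollary~\ref{cor_main}]
Let $X$ and $\cF$ be as in Theorem~\ref{intro_main}.
\begin{enumerate}
\item If $\cF$ is canonical, then it is non-dicritical.
\item If $X$ is smooth, or has canonical singularities, then $\cF$ is canonical if and only if it is log canonical and non-dicritical.
\item If $X$ is projective and $\cF$ is canonical, then the algebraic part of $\cF$ is induced by an almost holomorphic map.
\end{enumerate}
\end{corollary}

For the toric foliation given by a subspace $W\subseteq N\otimes\bC$, the non-invariant toric divisors correspond to the rational rays in $W$. The proof in \cite{CC23} starts from such a ray and moves it inside $W$ until the discrepancy becomes negative. We show that an arbitrary foliation has enough polyhedral structure for an argument of this kind. No reduction of foliation singularities is needed.

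\begin{theorem}[cf.\ Theorem~\ref{polyhedral}]\label{intro_poly}
Let $\cF$ be any foliation on a normal variety $X$, and let $f_1,\dots,f_N$ be non-zero rational functions. Consider the vectors
\[\lambda\,(\ord_Ef_1,\dots,\ord_Ef_N),\]
where $\lambda\in\bQ_{\geq0}$ and $E$ is a non-invariant divisor on a birational model of $X$. They are the rational points of a finite union of rational polyhedral cones.
\end{theorem}

For algebraically integrable foliations, this is the theorem of Bieri and Groves \cite{BG84} applied to the generic leaf. In general, it is a statement about solutions of algebraic differential equations.

Theorem~\ref{intro_poly} allows us to minimize orders of functions among non-invariant divisors. Along the fibers over $X$ of a suitable minimizer, the foliation is purely transcendental. A Wronskian argument then bounds the discrepancy. This gives the following statement, from which we deduce Theorem~\ref{intro_main}.

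\begin{theorem}[$=$ Theorem~\ref{flat}]
Let $\cF$ be a foliation on a normal variety $X$ with $K_\cF$ $\bQ$-Cartier, defined by a rational form $\omega$. Let $\tau=h\,\omega^{\otimes m}$, where $h\in\bC(X)^*$ and $m\in\bZ$, and suppose that every component of $\on{div}_X(\tau)$ is invariant. If $\tau$ has non-zero order along some non-invariant divisor over $X$, then $\cF$ is dicritical and $a(E,\cF)\leq-1$ for some non-invariant divisor $E$ over $X$.
\end{theorem}

Some of the techniques have earlier sources. Lemma~\ref{approx} adapts the Newton polygon method for series solutions of differential equations, as in \cite{GS91}. Lemma~\ref{jets} uses differentiation in a parameter, as in \cite{EKL95}. Wronskians along foliations of higher rank appear in \cite{Ete21}. The last section relies on \cite{CP19} and \cite{Keb13}. Our proof of Theorem~\ref{intro_main} needs $K_X$ to be $\bQ$-Cartier, and we do not settle the case where only $K_\cF$ is.

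\section{Preliminaries}

We work over $\bC$. All valuations and derivations of function fields are trivial on $\bC$.

\subsection{Basics on foliations}
Let $X$ be a normal variety of dimension $n$ with function field $\bK$. A \emph{foliation} is a saturated subsheaf $\cF\subseteq\cT_X$ closed under the Lie bracket. We denote its rank by $r$ and its corank by $c$. We assume $0<r<n$, as our results are trivial or classical otherwise. The generic stalk $F\subseteq\on{Der}(\bK)$ determines a foliation $\cF_Y$ on every normal model $Y$ of $\bK$.

A non-zero $\xi\in\bigwedge^rF$ gives compatible canonical divisors $K_{\cF_Y}=-\on{div}_Y(\xi)$. If $K_\cF$ is $\bQ$-Cartier, $\pi\colon Y\to X$ is birational, and $E\subseteq Y$ is a prime divisor, then
\[a(E,\cF)=\ord_E(K_{\cF_Y}-\pi^*K_\cF).\]
Put $\iota(E)=0$ if $E$ is invariant and $\iota(E)=1$ otherwise. The foliation is \emph{canonical} (resp.\ \emph{log canonical}) if $a(E,\cF)\geq0$ (resp.\ $\geq-\iota(E)$) for all $E$.

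We fix a rational $c$-form $\omega$ with kernel $F$. Then $\on{div}_Y(\omega)=K_Y-K_{\cF_Y}$ for compatible choices. There is a $\bK$-linear form $\eta_\omega\colon F\to\bK$ such that $L_\theta\omega=\eta_\omega(\theta)\omega$ for $\theta\in F$.

\begin{definition}[\cite{CC23}]\label{def_nd}
$\cF$ is \emph{non-dicritical} if $\dim c_X(E)\geq c$ for every non-invariant divisor $E$ over $X$. Otherwise it is \emph{dicritical}.
\end{definition}

A non-invariant divisor $E$ with center $Z$ carries an induced foliation $\cF_E$ of rank $r-1$. We put $\cH_E=\cF_E\cap\cT_{E/Z}$.

\begin{lemma}\label{fibers}
If $\cF$ is non-dicritical, then $\cH_E=\cT_{E/Z}$ for every non-invariant divisor $E$ over $X$.
\end{lemma}
\begin{proof}
Let $e=r-1-\on{rank}\cH_E$. Choose functions $z_1,\dots,z_e$ on $Z$ whose differentials are independent on $\cF_E$, and let $T$ be a component of a general fiber of $(z_1,\dots,z_e)$ on $E$. At a general point of $T$, the ambient foliation is regular and transverse to $T$. So blowing up $T$ gives a non-invariant divisor. Its center has dimension $\dim Z-e$. Hence $\dim Z-e\geq c$, that is, $\on{rank}\cH_E\geq n-1-\dim Z$.
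\end{proof}

A foliation is \emph{purely transcendental} if no algebraic curve through a very general point is tangent to it. Every foliation is the pullback of a purely transcendental one by a dominant rational map with connected fibers. This map induces its \emph{algebraic part} (see \cite[Section 2]{LPT18}). A foliation which contains the relative tangent sheaf of a map with connected fibers is a pullback from the base \cite[Lemma 6.7]{AD13}.

\subsection{Basics on valuations}
We call a valuation of $\bK$ \emph{divisorial} if it is $\lambda\ord_E$ with $\lambda\in\bQ_{\geq0}$, so the trivial valuation is included. We write $\cV(F)$ for the set of divisorial valuations for which $\lambda=0$ or $E$ is non-invariant.

\begin{definition}
Let $w$ be a valuation of $\bK$ and $L$ be a valued extension of $(\bK,w)$.
\begin{enumerate}
\item Elements $f_1,\dots,f_k\in\bK^*$ are \emph{independent} at $w$ if $w(\sum c_mf^m)=\min w(f^m)$ for every non-zero Laurent polynomial with coefficients $c_m\in\bC^*$. Equivalently, their initial forms are algebraically independent.
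\item A derivation $\theta\colon\bK\to L$ is \emph{bounded} if $w(\theta f)\geq w(f)$ for all $f$. If $w$ is real valued, then $\theta$ is \emph{Euler} if $w(\theta f-w(f)f)>w(f)$ for all $f\neq0$.
\item A tuple $x_1,\dots,x_p\in\bK^*$ is \emph{adapted} to $w$ if there are bounded $\theta_1,\dots,\theta_p\in F$ such that $\det(\theta_ix_j/x_j)$ has value $0$.
\end{enumerate}
\end{definition}

A $\bQ$-valued valuation is divisorial if and only if it has $n$ independent elements.

Let $w=\lambda\ord_E$ with $\lambda>0$, and let $t$ be a local equation of $E\subseteq Y$. The bounded derivations of $\bK$ form the stalk $T_w$ of $\cT_Y(-\log E)$ at the generic point of $E$. Its dual is spanned by the forms $\dlog f$. These lattices extend $w$ to rational differential forms. The Euler derivations form the class of $\lambda t\partial_t$ modulo $\fm_wT_w$. An Euler derivation $R$ satisfies
\begin{equation}\label{euler_forms}
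w(L_R\alpha-w(\alpha)\alpha)>w(\alpha)
\end{equation}
for every non-zero form $\alpha$.

The module $F_w=F\cap T_w$ is a direct summand of $T_w$, and its reduction is the kernel of the leading part of $\omega$. The divisor $E$ is non-invariant if and only if this reduction contains the Euler class. In that case $w(\omega)=\lambda\ord_E\omega$, and $\eta_\omega(R)\equiv w(\omega)$ modulo $\fm_w$ for every Euler derivation $R\in F$.

\begin{lemma}\label{criterion}
Let $w$ be a valuation of $\bK$ whose value group is a cyclic subgroup of $\bQ$, and let $L$ be a valued extension. Suppose that there are $n$ linearly independent bounded derivations $\bK\to L$. Then $w$ is divisorial. Moreover, $w\in\cV(F)$ if $F\otimes L$ contains an Euler derivation, and adaptedness can be tested with bounded elements of $F\otimes L$.
\end{lemma}
\begin{proof}
Let $\theta_1,\dots,\theta_n$ be the given derivations. As $f_1,\dots,f_n$ runs over the transcendence bases, the values of $\det(\theta_if_j/f_j)$ are non-negative and lie in one coset of $w(\bK^*)$. Choose a basis for which this value is minimal.

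Suppose that the basis is not independent. Take $G=\sum c_mf^m$ with $w(G)>\min w(f^m)$ and with as few terms as possible. After dividing by one term, we may assume that $G$ has a constant term and that all its terms have value $0$. Some $G_j=f_j\,\partial G/\partial f_j$ is non-zero. It has fewer terms, so $w(G_j)=0$. Replacing $f_j$ by $G$ multiplies the determinant by $G_j/G$, which contradicts minimality. Hence $w$ is divisorial.

The other assertions follow because the bounded elements of $F\otimes L$ form the module $F_w\otimes\cO_L$.
\end{proof}

Let $v=\ord_E$ with $E$ non-invariant, and fix a uniformizer $t$. We put $\ini f=(t^{-v(f)}f)|_E$ and $\ini\omega=(t^{-v(\omega)}\omega)|_E$. The form $\ini\omega$ defines $\cF_E$.

\begin{lemma}\label{perturb}
Let $u$ be the valuation of $\bC(E)$ given by an $\cF_E$-non-invariant divisor, and let $\nu(f)=(v(f),u(\ini f))$ be the composite valuation. Let $S\subseteq\bK^*$ be finite. For every small rational $\ve>0$, there is $w\in\cV(F)$ such that
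\[w(f)=v(f)+\ve u(\ini f)\ \ (f\in S),\qquad w(\omega)=v(\omega)+\ve u(\ini\omega),\]
and elements of $S$ which are independent at $\nu$ are independent at $w$.
\end{lemma}
\begin{proof}
Choose $y$ with $\nu(y)=(0,1)$, and lifts $z_3,\dots,z_n$ of a transcendence basis of the residue field of $u$. Write $\omega$ in terms of $\dlog t,\dlog y,\dlog z_i$. Add $t,y,z_i$ and the non-zero coefficients of $\omega$ to $S$. Take a projective log resolution on which the elements of $S$ are locally monomial and the coefficients of $\omega$ generate an invertible fractional ideal.

The center of $\nu$ is a stratum of codimension two, with local equations $y_1,y_2$. Let $w$ be the monomial valuation with $w(y_i)=v(y_i)+\ve u(\ini y_i)$. Each element of $S$ is a unit times a monomial in $y_1,y_2$, which gives the assertions on values and on independence. The leading parts of $\omega$ at $w$ and at $\nu$ agree. They involve neither $\dlog t$ nor $\dlog y$, since $v$ and $u$ are non-invariant. So $w\in\cV(F)$.
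\end{proof}

\subsection{The transverse frame bundle}\label{frames}
Over the locus where $X$ and $\cF$ are regular, consider the frame bundle of $\cT_X/\cF$, and let $\bK^{(1)}$ be its function field. The Bott connection lifts every $\theta\in F$ to $\bK^{(1)}$, compatibly with brackets. The lifts span a foliation $F^{(1)}$ of rank $r$. This construction does not depend on the model, and we write $F^{(p)}$ for its iterates. We use four properties.

\begin{enumerate}
\item[(a)] Every $w=\lambda\ord_E\in\cV(F)$ extends to $w^{(1)}\in\cV(F^{(1)})$, by taking the preimage of $E$ in the frame bundle of a model containing $E$. Elements of $F_w$ lift to bounded derivations. Conversely, every element of $\cV(F^{(1)})$ restricts to an element of $\cV(F)$, by Lemma~\ref{criterion}.
\item[(b)] Let $g_1,\dots,g_r\in\bK$ have independent differentials on $F$, and let $\partial_1,\dots,\partial_r\in F$ be the dual basis. The tautological frame is represented by derivations $\partial_{r+1},\dots,\partial_n\colon\bK\to\bK^{(1)}$ which kill the $g_j$. The derivations $\partial_1,\dots,\partial_n$ are linearly independent, and they commute with $\partial_1,\dots,\partial_r$. If $f$ runs over generators of $\bK$, then the $\partial_if$ generate $\bK^{(1)}$ over $\bK$.
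\item[(c)] The function $y_\omega=\omega(\partial_{r+1},\dots,\partial_n)$ satisfies $\theta y_\omega=\eta_\omega(\theta)y_\omega$ for $\theta\in F^{(1)}$. Applying this to an Euler derivation gives $w'(y_\omega)=(w'|_\bK)(\omega)$ for all $w'\in\cV(F^{(1)})$.
\item[(d)] Let $\kappa_1,\dots,\kappa_c$ be local transverse coordinates and $M$ be the matrix of the frame. The form $\widetilde\omega=(\det M)^{-c-1}\bigwedge d\kappa_i\wedge\bigwedge dM_{ij}$ does not depend on the $\kappa_i$. It is a closed rational form defining $F^{(1)}$, and $w^{(1)}(\widetilde\omega)=0$ for all $w\in\cV(F)$.
\end{enumerate}

\section{Power series solutions of differential equations}\label{sec_ode}

In this section, $L$ is a field which is complete for a valuation $w$ with value group $\bR$. We assume that its valuation ring contains an algebraically closed field $k\supseteq\bC$ which maps onto the residue field. Every real valued field over $\bC$ has an extension of this kind.

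Let $\bB\subseteq L[[s]]$ be the ring of series with bounded coefficients, with $w(\sum c_is^i)=\inf w(c_i)$. A series is \emph{overconvergent} if $w(c_i)\geq\ve i$ for some $\ve>0$ and all large $i$. Consider the subring
\[\cE=\bigoplus_{\lambda\in k}e^{\lambda s}L[s]\subseteq\bB.\]
The series $s^ie^{\lambda s}$ are linearly independent over $k$, so $w(\sum e^{\lambda s}p_\lambda)=\min w(p_\lambda)$. For $P\in L[y_0,\dots,y_m]$, we write $P(f)=P(f,f',\dots,f^{(m)})$ and $P_j=\partial P/\partial y_j$.

\begin{lemma}\label{approx}
Let $f\in\bB$ satisfy $P(f)=0$ with $P\neq0$. Suppose that for every partial derivative $Q$ of $P$, of any order, with $Q(f)\neq0$, we have
\begin{equation}\label{leading}
w(Q(f)-be^{\lambda s})>w(b)
\end{equation}
for some $b\in L^*$ and some $\lambda\in k$ which depends only on $w(b)$. Then $f$ lies in the closure of $\cE$.
\end{lemma}
\begin{proof}
Suppose that $\gamma=\sup_{\varphi\in\cE}w(f-\varphi)$ is finite. Let $v_d$ be the minimum of $w(Q(f))$ over the partial derivatives $Q$ of order $d$. Take the largest $d$ for which $v_d+d\gamma$ is minimal. As $v_0=\infty$, we have $d\geq1$. Choose $Q$ of order $d-1$ such that $\min_jw(Q_j(f))=v_d$.

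Let $\varphi\in\cE$ be such that $z=f-\varphi$ has value sufficiently close to $\gamma$. Taylor's formula gives
\[Q(\varphi)=Q(f)-\sum_jQ_j(f)z^{(j)}+(\text{terms of degree at least $2$ in }z).\]
We read this modulo series of value $>v_d+\gamma$. The terms of degree $e\geq2$ disappear, because $v_{d-1+e}+e\gamma>v_d+\gamma$. Since $w(Q(f))\geq v_{d-1}\geq v_d+\gamma$, condition \eqref{leading} allows us to replace $Q(f)$ by an element of $\cE$. It also allows us to replace the linear term by $be^{\lambda s}\Lambda z$, where $w(b)=v_d$ and $0\neq\Lambda\in k[d/ds]$. As $Q(\varphi)\in\cE$, we obtain
\[\Lambda z=\psi+\zeta,\qquad\psi\in\cE,\quad w(\zeta)>\gamma.\]
Let $z_1$ be the solution of $\Lambda z_1=\zeta$ with zero initial conditions. Its coefficients are $k$-linear combinations of those of $\zeta$, so $w(z_1)>\gamma$. The series $z-z_1$ is killed by a non-zero element of $k[d/ds]$, so it lies in $\cE$. Thus $f-z_1\in\cE$, which contradicts the definition of $\gamma$.
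\end{proof}

\begin{lemma}\label{overconv}
In Lemma~\ref{approx}, suppose that $\lambda=0$ for all $Q$, and that $w(P_j(f))>w(P_m(f))$ for all $j<m$, where $m\geq1$. Then $f$ is overconvergent, and so is every solution $u\in L[[s]]$ of $\sum_jP_j(f)u^{(j)}=0$.
\end{lemma}
\begin{proof}
The derivation $D(e^{\lambda s}p)=\lambda e^{\lambda s}p$ of $\cE$ commutes with $d/ds$ and extends to the closure of $\cE$. Hence $\sum_jP_j(f)(Df)^{(j)}=0$. The series $Df$ lies in the closure of $\bigoplus_{\lambda\neq0}e^{\lambda s}L[s]$, where $d/ds$ preserves $w$. So the hypothesis forces $Df=0$. This means that $f$ lies in the closure of $L[s]$, that is, its coefficients tend to $0$.

Write $f=\varphi+az$, where $\varphi$ is a truncation of $f$, the element $a\in L^*$ has large value, $w(z)>0$, and $z=O(s^{m+1})$. Divide the equation $P(\varphi+az)=0$ by $ab$, where $b$ is the constant given by \eqref{leading} for $P_m$. It takes the form
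\[z^{(m)}=G(s,z,\dots,z^{(m)}),\]
where $G$ is a polynomial whose coefficients have positive value. This form is preserved by the substitution $s\mapsto s/h$ if $w(h)>0$ is small. After this substitution, the coefficients of $z$ have non-negative value, by induction on the degree. So $f$ is overconvergent.

It follows that the $P_j(f)/P_m(f)$, for $j<m$, are overconvergent series of positive value. The same substitution and induction then apply to the linear equation.
\end{proof}

\begin{lemma}\label{expansion}
Let $K$ be a field of finite transcendence degree over $\bC$, with a real valuation $\mu$ and an Euler derivation $R\colon K\to K$. For $f\in K$, define $f_0=f$ and $f_{j+1}=(R-\gamma_j)f_j$, where $\gamma_j=\mu(f_j)$. Then either some $f_j$ is zero, or the strictly increasing sequence $\gamma_j$ tends to infinity.
\end{lemma}
\begin{proof}
Embed $K$ in a field $L$ as above. The Taylor map $\Phi(y)=\sum_iR^iy\,s^i/i!$ is a homomorphism of differential rings $K\to\bB$, and $w(\Phi y)=\mu(y)$. For $\lambda=\mu(y)$, the derivative of $e^{-\lambda s}\Phi y$ is $e^{-\lambda s}\Phi(Ry-\lambda y)$. Hence $w(\Phi y-ye^{\lambda s})>\mu(y)$.

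Since $f,Rf,R^2f,\dots$ are algebraically dependent, Lemma~\ref{approx} applies to $\Phi f$. So for every $N$ there is a non-zero polynomial $\Lambda$ over $k$ with $w(\Lambda(d/ds)\Phi f)>N$. The same inequality then holds for each $f_j$. The constant term of $\Lambda(d/ds)\Phi f_j$ is $\Lambda(\gamma_j)f_j$, up to an element of value $>\gamma_j$. Thus every $\gamma_j\leq N$ is a root of $\Lambda$.
\end{proof}

\section{Non-invariant divisors and polyhedral cones}

The goal of this section is the following theorem.

\begin{theorem}\label{polyhedral}
Let $f_1,\dots,f_N\in\bK^*$ and $0\leq k\leq N$. Then
\[\{(w(f_1),\dots,w(f_N))\mid w\in\cV(F),\ f_1,\dots,f_k\text{ are independent at }w\}\]
is the set of rational points of a finite union of rational polyhedral cones.
\end{theorem}

We first move each valuation along the leaves until one of finitely many tuples is adapted to it. We then show that the valuations with a fixed adapted $r$-tuple are monomial on finitely many models.

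\subsection{Adapted tuples}

\begin{proposition}\label{adapt}
Let $x_1,\dots,x_p\in\bK^*$ with $0\leq p<r$, and let $S\subseteq\bK^*$ be finite. There is a finite set $S'\subseteq\bK^{(1)}$ with the following property. If $x_1,\dots,x_p$ is adapted to $w\in\cV(F)$, then there are $w'\in\cV(F^{(1)})$ and $x_{p+1}\in S'$ such that
\begin{enumerate}
\item $x_1,\dots,x_{p+1}$ is adapted to $w'$, and
\item $w'=w$ on $S$, and elements of $S$ which are independent at $w$ are independent at $w'$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that the $dx_j$ are independent on $F$. Complete the $x_j$ to functions $g_1,\dots,g_r$ as in Section~\ref{frames}(b), and put $\partial=\partial_r$. Then $\partial x_j=0$. We may also assume that $S$ contains $g_r$, contains no constant, and generates $\bK$.

For $f\in S$, take a relation $P(f,\partial f,\dots,\partial^mf)=0$ over $\bC$ with $m$ minimal and $P$ irreducible. Then $m\geq1$ and $P_m(f)\neq0$. The elements $\partial_1f,\dots,\partial_nf$ are killed by $\sum_jP_j(f)\partial^j$. As $f,\dots,\partial^{m-1}f$ are algebraically independent, some $m$ of these elements have non-zero Wronskian with respect to $\partial$. Let $W_j$ be the Wronskian of the first $j$ of them, with $W_0=1$. Then
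\begin{equation}\label{factor}
\sum_jP_j(f)\partial^j=P_m(f)(\partial-b_m)\cdots(\partial-b_1),\qquad b_j=\frac{\partial W_j}{W_j}-\frac{\partial W_{j-1}}{W_{j-1}}.
\end{equation}
Let $S_1$ consist of the non-zero elements among $f$, $\partial_if$, $W_j$, and $Q(f)$, where $f$ runs over $S$ and $Q$ runs over all partial derivatives of the corresponding $P$. Put $S'=(S_1\cup\partial S_1)\setminus\{0\}$. This set generates $\bK^{(1)}$.

Now let $w$ be given, and denote $w^{(1)}$ again by $w$. Put
\[\rho=\sup\Big\{\frac{w(y)-w(\partial^iy)}{i}\ \Big|\ y\in S',\ i\geq1\Big\}.\]
This is a real number, because $\partial g_r=1$ and a non-zero multiple of $\partial$ is bounded.

We show that the supremum is attained. Suppose that it is not. Embed $\bK^{(1)}$ in a field $L$ as in Section~\ref{sec_ode}, choose $h\in L$ of value $\rho$, and put $\Phi_h(y)=\sum_i\partial^iy\,(hs)^i/i!$. For $y\in S'$, this series lies in $\bB$ and has value $w(y)$. For $y\in S_1$, its derivative $h\Phi_h(\partial y)$ has value $\rho+w(\partial y)>w(y)$. Therefore $w(\Phi_hy-y)>w(y)$ for $y\in S_1$. In particular, the series $h\Phi_h(b_j)$ have positive value.

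By \eqref{factor}, Lemma~\ref{overconv} applies to $\Phi_hf$ and the rescaled equation, for each $f\in S$. So $\Phi_hf$ and the $\Phi_h(\partial_if)$ are overconvergent. Every $y\in S'$ is a differential polynomial in the $f$ and the $\partial_if$, so $\Phi_hy$ is overconvergent too. Thus the quotients defining $\rho$ are at most $\rho-\ve$ for some $\ve>0$ and all large $i$. The finitely many remaining ones are smaller than $\rho$. This is a contradiction.

So the supremum is attained by some $y=x_{p+1}\in S'$, and $\rho\in\bQ$. Let $\bB_\rho\subseteq\bK^{(1)}[[s]]$ be the ring of series $\sum c_is^i$ for which $w(c_i)+i\rho$ is bounded below. The minimum of these numbers defines a valuation on the fraction field $L'$ of $\bB_\rho$, with cyclic value group. The Taylor map $\Phi(y)=\sum_i\partial^iy\,s^i/i!$ sends $S'$ into $\bB_\rho$, so it embeds $\bK^{(1)}$ in $L'$. Let $w'$ be the induced valuation. We have $w'=w$ on $S'$. Looking at constant terms gives $w'\leq w$ on $\bC[S']$. This proves (2).

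A $w$-bounded derivation $\theta$ of $\bK^{(1)}$ acts on $\bB_\rho$ coefficientwise, and $\theta\circ\Phi\colon\bK^{(1)}\to L'$ is bounded for $w'$. A basis of $T_w$ gives linearly independent derivations, as one sees at $s=0$. If $\theta\in F^{(1)}$, then $\theta\circ\Phi\in F^{(1)}\otimes L'$, because
\[\theta\circ\Phi=\sum_i\frac{(-s)^i}{i!}\,\Phi\circ(\on{ad}\partial)^i\theta.\]
The bounded derivation $\delta=s\frac{d}{ds}\circ\Phi=s\,\Phi\circ\partial$ also lies in $F^{(1)}\otimes L'$. If $R\in F^{(1)}$ is Euler for $w$, then $R\circ\Phi+\rho\delta$ is Euler for $w'$. By Lemma~\ref{criterion}, $w'\in\cV(F^{(1)})$.

Finally, $\Phi x_j=x_j$ and $\delta x_j=0$ for $j\leq p$, while $\delta x_{p+1}$ has value $w'(x_{p+1})$. Let $\theta_1,\dots,\theta_p$ show that $x_1,\dots,x_p$ is adapted to $w$. Then $\theta_1\circ\Phi,\dots,\theta_p\circ\Phi,\delta$ prove (1).
\end{proof}

\subsection{Cones of monomial valuations}

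\begin{proposition}\label{cones}
Let $x_1,\dots,x_r\in\bK^*$, and let $S\subseteq\bK^*$ be finite. The set
\[\mathcal W=\{w^{(1)}\mid w\in\cV(F),\ x_1,\dots,x_r\text{ is adapted to }w\}\]
is covered by finitely many subsets of $\cV(F^{(1)})$ of the following form: the rational points of a rational polyhedral cone of monomial valuations at a stratum of a log smooth model $(Y,B)$ of $\bK^{(1)}$, where $B$ supports the divisors of the elements of $S$.
\end{proposition}
\begin{proof}
It suffices to show that every ultrafilter on $\mathcal W$ has a member contained in one such subset. We fix an ultrafilter, and ``almost all'' refers to it. In this proof, $n$ denotes the transcendence degree of $\bK^{(1)}$, and all functions are taken in $\bK^{(1)}$.

Let $\theta_1,\dots,\theta_r\in F^{(1)}$ be the basis dual to $\dlog x_1,\dots,\dlog x_r$. These derivations commute, and they are bounded for every $w\in\mathcal W$. Write $\theta_b=\sum b_j\theta_j$ for $b\in\bR^r$, and put $a(w)=(w(x_1),\dots,w(x_r))$. Then $\theta_{a(w)}$ is Euler for $w$.

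The functions $f$ with $w(f)\geq0$ for almost all $w$ form a valuation ring $\cO_\nu$. The $\theta_j$ are bounded for the corresponding valuation $\nu$.

\begin{claim}\label{c1}
On every projective model $Y$, almost all $w$ have the same center as $\nu$.
\end{claim}
\begin{claimproof}
Choose $u_1,\dots,u_d\in\cO_\nu$ lifting a transcendence basis of the residue field. We may pass to a higher model. So assume that $Y$ is smooth and that the $\theta^\beta u_i$ with $|\beta|\leq n+1$ are regular at the center $\zeta$ of $\nu$. Let $T$ be the closure of $\zeta$. The $\theta_j$ act on the residue field of $\nu$. They preserve $\bC(T)$, since this field is algebraic over the residues of the $u_i$ and contains those of the $\theta_ju_i$.

Shrink $Y$ around $\zeta$ so that these $\theta^\beta u_i$ are regular, $T$ is smooth, the $du_i$ form a basis of $\Omega_T$, and the $\theta_j$ span a subbundle $\mathcal D\subseteq\cT_T$. Almost every $w$ has a center $p\in T$. Fix such a $w$, put $R=\theta_{a(w)}$, and suppose that $p\neq\zeta$. Let $q$ be a polynomial relation of least degree among the $u_i(p)$, and put $y=q(u)$. Then $w(y)>0$ and $d(y|_T)(p)\neq0$.

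The vector field $R|_T$ vanishes at $p$, as $w(Ru_i)>0$. Its linear part at $p$ takes values in $\mathcal D$, since $R|_T$ is a section of $\mathcal D$. It kills $\mathcal D$, since $R$ commutes with the $\theta_j$. So its square is zero, and
\begin{equation}\label{square}
d(R^jy|_T)(p)=0\quad\text{for }2\leq j\leq n+1.
\end{equation}

On the other hand, consider $M=\sum_{j\geq0}\cO_w\,d(R^jy)$. It consists of forms of positive value, so it is a free $\cO_w$-module of rank at most $n$. The operator $L_R$ acts linearly on $M/\fm_wM$, with cyclic vector $dy$. Filtering $M$ by value and using \eqref{euler_forms}, we see that its eigenvalues are positive. So it is invertible, and Nakayama's lemma gives
\[dy=\sum_{j=2}^{n+1}c_j\,d(R^jy),\qquad c_j\in\cO_w.\]
This identity holds in the free module $\Omega_{Y,p}\otimes\cO_w$. Its image in $\Omega_{T,p}\otimes\cO_w/\fm_w$ contradicts \eqref{square}.
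\end{claimproof}

Let $V\subseteq\bQ^r$ be the smallest subspace which contains $a(w)$ for almost all $w$. Given $f\neq0$, apply Claim~\ref{c1} to a model on which the $\theta_jf/f$ are regular at the center of $\nu$. We find that $\theta_{a(w)}f/f\equiv w(f)$ modulo $\fm_\nu$ for almost all $w$. The corresponding vectors $a(w)$ span $V$. So the residue of $\theta_bf/f$ is a $\bQ$-valued linear function of $b\in V$. We may thus regard $\nu$ as taking values in $V^*$, in such a way that
\begin{equation}\label{toral}
\theta_bf/f\equiv\langle b,\nu(f)\rangle\bmod\fm_\nu,\qquad w(f)=\langle a(w),\nu(f)\rangle\text{ for almost all }w.
\end{equation}
Here $\gamma\in V^*$ is positive if $\langle a(w),\gamma\rangle>0$ for almost all $w$. This is a total order, by the minimality of $V$. The $\nu(x_j)$ span $V^*$. Hence every $f\neq0$ has a power which is a monomial in the $x_j$ times a unit of $\cO_\nu$.

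Let $0=\Gamma_0\subsetneq\dots\subsetneq\Gamma_h=V^*$ be the convex subgroups. Denote by $\cO_\ell$, $\fm_\ell$, and $K_\ell$ the ring, the maximal ideal, and the residue field of the valuation $\nu$ modulo $\Gamma_\ell$. The $\theta_j$ act on $K_\ell$. For $\ell\geq1$, choose $b_\ell\in V_\bR$ which kills $\Gamma_{\ell-1}$ and induces an order-preserving embedding $\Gamma_\ell/\Gamma_{\ell-1}\to\bR$. Then $\mu_\ell=\langle b_\ell,\nu\rangle$ induces a real valuation of $K_\ell$. Put $R_\ell=\theta_{b_\ell}$.

\begin{claim}\label{c2}
If $b\in V_\bR$ kills $\Gamma_\ell$, then $\theta_bf/f\equiv\langle b,\nu(f)\rangle$ modulo $\fm_\ell$ for all $f\neq0$. In particular, $R_\ell$ is an Euler derivation of $(K_\ell,\mu_\ell)$ for all $\ell\geq1$.
\end{claim}
\begin{claimproof}
The case $\ell=0$ is \eqref{toral}. Assume the congruence for $\ell-1$. Then $R_\ell$ is Euler for $\mu_\ell$, and $\mu_\ell(\theta_bf)>\mu_\ell(f)$ for all $f\in K_\ell^*$. Monomials in the $x_j$ are eigenvectors of $\theta_b$, so it suffices to show that $\theta_b$ is zero on $K_\ell$.

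Suppose that $\gamma=\mu_\ell(\theta_bf)$ is finite for some $f\in K_\ell$. In the sequence of Lemma~\ref{expansion}, take the first $j$ with $\mu_\ell(f_j)\geq\gamma$. Then $\theta_bf_j$ has value $>\gamma$. But $\theta_bf_j=\prod_{i<j}(R_\ell-\gamma_i)\theta_bf$ has value $\gamma$, since all the $\gamma_i$ in the product are smaller than $\gamma$.
\end{claimproof}

Consider the volume form $\Omega=\dlog x_1\wedge\dots\wedge\dlog x_r\wedge\widetilde\omega$. By Section~\ref{frames}(d), we have $L_{\theta_j}\Omega=0$, and $w(\Omega)=0$ for all $w\in\mathcal W$. Hence
\[J(f_1,\dots,f_n):=\dlog f_1\wedge\dots\wedge\dlog f_n/\Omega\]
lies in $\cO_\nu$ for all non-zero $f_1,\dots,f_n$.

\begin{claim}\label{c3}
There are $f_1,\dots,f_n$ with $\nu(J(f))=0$.
\end{claim}
\begin{claimproof}
Given a tuple with $\nu(J)\in\Gamma_\ell$, we construct one with $\nu(J)\in\Gamma_{\ell-1}$. By multilinearity, we may assume that the tuple is $(x_I,u_1,\dots,u_d)$, where $x_I$ consists of some of the $x_j$ and the $u_i$ are units of $\cO_\nu$. Write $R=R_\ell$, and let $\mu$ be the pullback of $\mu_\ell$ to $\cO_\ell$, with value $\infty$ on $\fm_\ell$. The expression
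\[\widetilde J(y)=\dlog x_I\wedge dy_1\wedge\dots\wedge dy_d/\Omega=y_1\cdots y_d\,J(x_I,y)\]
is multilinear, and $\mu(\widetilde J(y))\geq\sum\mu(y_i)$ for $y_i\in\cO_\nu$.

Fix $N>\mu(\widetilde J(u))$. By Lemma~\ref{expansion}, there are polynomials $\Lambda_i$ with simple real roots such that $\mu(\Lambda_i(R)u_i)>N$. By Lagrange interpolation, $u_i$ is a finite sum of elements $u_{i,\gamma}\in\cO_\nu$ with $\mu((R-\gamma)u_{i,\gamma})>N$. For some choice $y_i=u_{i,\gamma_i}$, we have $\mu(\widetilde J(y))<N$. Then $\mu(y_i)<N$, and so $\mu(y_i)=\gamma_i$ because $R$ is Euler.

Since $L_R$ kills $\Omega$ and the $\dlog x_j$, the Leibniz rule gives $\mu\big((R-\sum\gamma_i)\widetilde J(y)\big)>N$. Hence $\mu(\widetilde J(y))=\sum\gamma_i$. That is, $\mu(J(x_I,y))=0$, as required.
\end{claimproof}

Take $f_1,\dots,f_n$ as in Claim~\ref{c3}. Choose a projective log smooth model $(Y,B)$ such that $B$ supports the divisors of the $f_i$ and of the elements of $S$, and the $\theta_jf_i/f_i$ are regular at the center $\zeta$ of $\nu$.

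The form $\dlog f_1\wedge\dots\wedge\dlog f_n$ is a section of $\cO_Y(K_Y+B)$, and it has value $0$ at almost all $w$. So it is a generator at $\zeta$, and almost all $w$ have log discrepancy $0$ with respect to $(Y,B)$. Therefore $\zeta$ is the generic point of a stratum, and almost all $w$ are monomial in the local equations $y_1,\dots,y_d$ of the components of $B$ through $\zeta$. Moreover, the $\theta_j$ are sections of $\cT_Y(-\log B)$ near $\zeta$.

Define the level of $\gamma\in V^*$ as the least $\ell$ with $\gamma\in\Gamma_\ell$. Let $G$ be a finite set of positive elements which contains the $\nu(y_i)$ and a basis of each $\Gamma_\ell$. Choose an integer $N$ such that $N\gamma>\gamma'$ for all pairs $\gamma,\gamma'\in G$ in which the level of $\gamma'$ is at most that of $\gamma$. Let $\sigma\subseteq V_\bR$ be the cone on which all $\gamma\in G$ and all these $N\gamma-\gamma'$ are non-negative. For $b\in\sigma\cap V$, let $w_b$ be the monomial valuation with $w_b(y_i)=\langle b,\nu(y_i)\rangle$. For almost all $w$, we have $a(w)\in\sigma$ and $w=w_{a(w)}$.

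It remains to show that each $w_b$ lies in $\cV(F^{(1)})$. By the construction of $\sigma$, there is $\ell$ such that $b$ kills $\Gamma_\ell$ and is positive on $G\setminus\Gamma_\ell$. So the center of $w_b$ is the prime $\mathfrak p=(y_i\mid\nu(y_i)\notin\Gamma_\ell)$ of $\cO_{Y,\zeta}$. As almost all $w$ are monomial, we have $\mathfrak p=\fm_\ell\cap\cO_{Y,\zeta}$. By Claim~\ref{c2},
\[\theta_b\equiv\sum_iw_b(y_i)\,y_i\frac{\partial}{\partial y_i}\pmod{\mathfrak p\,\cT_Y(-\log B)}.\]
Thus $\theta_b\in F^{(1)}$ is Euler for $w_b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{polyhedral}]
Let $S=\{f_1,\dots,f_N\}$. By Section~\ref{frames}(a), the set in question does not change when $F$ is replaced by some $F^{(p)}$. Applying Proposition~\ref{adapt} $r$ times, we see that each of its points is realized by a valuation in $\cV(F^{(r)})$ to which one of finitely many $r$-tuples is adapted. By Proposition~\ref{cones}, the point is then realized on one of finitely many cones whose rational points all lie in $\cV(F^{(r+1)})$.

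On such a cone, the $w(f_j)$ are rational linear functions. The functions $f_1,\dots,f_k$ are independent at a monomial valuation if and only if the logarithmic form $\dlog f_1\wedge\dots\wedge\dlog f_k$ does not vanish at its center. This condition cuts out a union of faces. The theorem follows by taking the images of these faces.
\end{proof}

\section{Divisors with purely transcendental fibers}

In this section, $X$ is affine and $\tau=h\,\omega^{\otimes m}$ with $h\in\bK^*$ and $m\in\bZ$. We put $w(\tau)=w(h)+m\,w(\omega)$.

\subsection{Existence}

\begin{proposition}\label{extremal}
Suppose that $w(\tau)>0$ for some $w\in\cV(F)$ centered on $X$. Then there is a non-invariant divisor $E$ over $X$ such that $\ord_E\tau>0$ and $\cH_E$ is purely transcendental.
\end{proposition}
\begin{proof}
Let $\Sigma_0$ be the set of $w\in\cV(F)$ which are centered on $X$ and satisfy $w(\tau)=1$. We construct $f_k\in\cO(X)$ and non-empty sets $\Sigma_k\subseteq\Sigma_{k-1}$ for $k=1,\dots,n$.

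Choose $f_k$ such that $f_1,\dots,f_k$ are independent at some element of $\Sigma_{k-1}$. This is possible because the initial forms of elements of $\cO(X)$ generate a field of transcendence degree $n$. Among the $w\in\Sigma_{k-1}$ at which $f_1,\dots,f_k$ are independent, let $\Sigma_k$ consist of those which minimize $w(f_k)\geq0$. The minimum is attained. Indeed, by Section~\ref{frames}(a) and (c), we can apply Theorem~\ref{polyhedral} to $F^{(1)}$ and the list formed by $f_1,\dots,f_k$, $h$, $y_\omega$, and generators of $\cO(X)$.

Take an element of $\Sigma_n$. It has the form $v/v(\tau)$ with $v=\ord_E$. Let $Z$ be the center of $E$, and suppose that $\cH_E$ is not purely transcendental. Its algebraic part gives a field $\bC(Z)\subseteq K\subsetneq\bC(E)$, algebraically closed in $\bC(E)$, such that $\cF_E$ is pulled back from $K$. So $\ini\tau=\psi\,\omega_K^{\otimes m}$, where $\psi\in\bC(E)^*$ and $\omega_K$ is a form on $K$. Put
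\[\varphi_j=(\ini f_j)^{v(\tau)}\,\psi^{-v(f_j)}.\]
If $\varphi_1,\dots,\varphi_j\in K$, then every monomial in $f_1,\dots,f_j$ of $v$-value $0$ has its residue in $K$. For $j=n$, these residues generate a field of transcendence degree $n-1$. So there is a first index $k$ with $\varphi_k\notin K$.

Choose a divisorial valuation $u$ of $\bC(E)$, trivial on $K$, with $u(\varphi_k)<0$. It is non-invariant for $\cF_E$, and $u(\ini\tau)=u(\psi)$. Let $\nu$ be the composite of $v$ and $u$. The vector $\nu(f_j)$ is proportional to $(v(\tau),u(\psi))$ for $j<k$, but not for $j=k$. So a monomial in $f_1,\dots,f_k$ of $\nu$-value $0$ does not involve $f_k$, and its $v$-residue lies in $K$. As $u$ is trivial on $K$, the functions $f_1,\dots,f_k$ are independent at $\nu$.

Apply Lemma~\ref{perturb} to $f_1,\dots,f_k$, $h$, and generators of $\cO(X)$. For small $\ve$, the resulting $w\in\cV(F)$ is centered on $X$, because $u$ is trivial on $\bC(Z)$. The functions $f_1,\dots,f_k$ are independent at $w$, and
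\[\frac{w(f_j)}{w(\tau)}-\frac{v(f_j)}{v(\tau)}=\frac{\ve\,u(\varphi_j)}{w(\tau)v(\tau)}.\]
This is zero for $j<k$ and negative for $j=k$. So $w/w(\tau)$ lies in $\Sigma_{k-1}$ and contradicts the definition of $\Sigma_k$.
\end{proof}

\subsection{Discrepancies}

\begin{lemma}\label{jets}
Let $U$ be a smooth locally closed subvariety of an affine space, and let $\cH$ be a regular, purely transcendental foliation of rank $d\geq1$ on $U$. Then there are positive integers $a$ and $b$, with $b/a$ arbitrarily large, such that the polynomials of degree at most $a$ generate the $b$-jets along the leaf at some point of $U$.
\end{lemma}
\begin{proof}
Fix an integer $C\geq1$, and let $l\gg0$. Let $P_l$ be the space of polynomials of degree at most $l$. Let $P_l(p,j)$ be the subspace of those which vanish at $p$ to order at least $j$ along the leaf. On a dense open set $U'$, these subspaces form vector bundles for all $j\leq(C+1)l$. Consider the closed set
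\[B=\{(p,q)\in U'\times U\mid f(q)=0\text{ for all }f\in P_l(p,Cl)\}.\]
We show that the diagonal is an irreducible component of $B$.

Suppose that it is not. Let $\Lambda$ be a small piece of leaf through a very general point. Then $B\cap(\Lambda\times U)$ has a local analytic component $B'$ which contains the diagonal of $\Lambda$ and has dimension at least $d+1$. Let $e$ be the generic rank of the second projection $B'\to U$. Near a general point $(p_0,q_0)\in B'$, the image is a submanifold $M$ of dimension $e$.

Extend any element of $P_l(p_0,(C+1)l)$ to a holomorphic family $f_p\in P_l(p,(C+1)l)$, for $p\in\Lambda$. The derivatives of $f_p$ with respect to $p$ of order at most $l$ lie in $P_l(p,Cl)$. By Taylor's formula, $f_{p_0}(q)=O(|p-p_0|^{l+1})$ for $(p,q)\in B'$. So $f_{p_0}|_M$ vanishes to order $>l$ at $q_0$. As $P_l$ generates the $l$-jets of $M$, we get
\[\binom{l+e}{e}\leq\on{codim}P_l(p_0,(C+1)l)\leq\binom{(C+1)l+d}{d}.\]
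For $l$ large in terms of $C$ and $d$, this forces $e\leq d$.

The fibers of $B'\to U$ then have dimension at least $\dim B'-d$ everywhere, and the image contains $\Lambda$. So the preimage of $\Lambda$ is all of $B'$, that is, $B'\subseteq\Lambda\times\Lambda$. Near a very general point $(p,q)\in B'$, the fiber of $B'$ over $p$ is an open subset of an algebraic set of positive dimension, and it lies in $\Lambda$. This contradicts the assumption on $\cH$.

Thus a general point $p$ is an isolated common zero of $P_l(p,Cl)$. In the local ring $(\cO,\fm)$ of the leaf at $p$, this space generates an $\fm$-primary ideal $\mathfrak q\subseteq\fm^{Cl}$. Choose $l'$ such that $P_{l'}$ surjects onto $\cO/\mathfrak q$. For every $j$, the space $P_{l'+jl}$ surjects onto $\cO/\mathfrak q^j$, hence onto $\cO/\fm^{Cjl}$. Since $j$ and $C$ are arbitrary, the lemma follows.
\end{proof}

\begin{proposition}\label{wronskian}
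Suppose that $K_\cF$ is $\bQ$-Cartier and that every component of $\on{div}_X(\tau)$ is invariant. Let $E$ be a non-invariant divisor over $X$ such that $\ord_E\tau\neq0$ and $\cH_E$ is purely transcendental. Then $a(E,\cF)\leq-1$.
\end{proposition}
\begin{proof}
Put $v=\ord_E$, $d=\on{rank}\cH_E$, and $e=r-1-d$. Choose $z_1,\dots,z_e\in\cO(X)$ whose differentials are independent on $\cF_E$. The linear form $\eta=\dlog h+m\eta_\omega$ on $F$ is closed. It is regular on $\cF$ in codimension one, since $\on{div}_X(\tau)$ is invariant. Consider the foliation
\[F'=\{\theta\in F\mid\eta(\theta)=\theta z_1=\dots=\theta z_e=0\}.\]
The forms $\eta,dz_1,\dots,dz_e$ are integral on $F_v$. For an Euler derivation $R\in F_v$, we have $\eta(R)\equiv v(\tau)\neq0$ and $Rz_i\equiv0$ modulo $\fm_v$. So these forms are independent modulo $\fm_v$, and the reduction of $F'_v$ maps isomorphically onto the generic stalk of $\cH_E$.

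Let $\theta_1,\dots,\theta_d$ be a basis of $F'_v$. Let $\xi$ be the generator of $\bigwedge^rF_v$ whose contraction with $\eta\wedge dz_1\wedge\dots\wedge dz_e$ is $\xi'=\theta_1\wedge\dots\wedge\theta_d$. Take $K_\cF=-\on{div}_X(\xi)$. As $E$ is non-invariant, $\xi$ vanishes to order one along $E$ as an ordinary polyvector field. Hence
\begin{equation}\label{discr}
a(E,\cF)=-1-v(K_\cF),\qquad\on{div}_X(\xi')+K_\cF\geq0.
\end{equation}
We have to show that $v(K_\cF)\geq0$. If $d=0$, then $\xi'=1$, and this follows from \eqref{discr}.

Assume that $d\geq1$. Given $b\geq1$, put $N=\binom{b+d}{d}$ and $q=Nb/(d+1)$. For $g_1,\dots,g_N\in\cO(X)$, consider the Wronskian
\[W=\det(\theta_1^{\alpha_1}\cdots\theta_d^{\alpha_d}g_i)_{|\alpha|\leq b,\ 1\leq i\leq N}.\]
A change of basis of $F'$ acts on the rows by a block triangular matrix whose diagonal blocks are symmetric powers. So it multiplies $W$ by the $q$-th power of its determinant. Using a regular basis at the generic point of each prime divisor of $X$, we get $\on{div}_X(W)\geq q\on{div}_X(\xi')$ if $W\neq0$. By \eqref{discr},
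\begin{equation}\label{bound}
v(W)+q\,v(K_\cF)\geq0.
\end{equation}

The $\theta_j$ induce derivations of degree $0$ of the graded ring $\bC(E)[t^{\pm1}]$ of $v$. They define a foliation which projects isomorphically onto $\cH_E$, so it is purely transcendental. Choose finitely many elements of $\cO(X)$ whose initial forms generate the field $\bC(E)(t)$, and let $v_0$ be the maximum of their values. Apply Lemma~\ref{jets} to a small open subset of the affine variety defined by these initial forms. We obtain $a$, $b$, and monomials $g_1,\dots,g_N$ of degree at most $a$ in the chosen elements, such that the Wronskian of the initial forms of the $g_i$ is non-zero.

Then $v(W)=\sum v(g_i)\leq Nav_0$. By \eqref{bound}, $v(K_\cF)\geq-(d+1)v_0a/b$. As $b/a$ can be arbitrarily large, we conclude that $v(K_\cF)\geq0$.
\end{proof}

\begin{theorem}\label{flat}
Let $\cF$ be a foliation on a normal variety $X$, not necessarily affine, with $K_\cF$ $\bQ$-Cartier. Let $\tau=h\,\omega^{\otimes m}$ be such that every component of $\on{div}_X(\tau)$ is invariant. If $\tau$ has non-zero order along some non-invariant divisor over $X$, then $\cF$ is dicritical and $a(E,\cF)\leq-1$ for some non-invariant divisor $E$ over $X$.
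\end{theorem}
\begin{proof}
We may assume that $X$ is affine and, after replacing $\tau$ by $\tau^{-1}$ if necessary, that the order is positive. Let $E$ be given by Proposition~\ref{extremal}. By Proposition~\ref{wronskian}, $a(E,\cF)\leq-1$. In particular, $E$ is exceptional, so its fibers over its center $Z$ have positive dimension. Since $\cH_E$ is purely transcendental, $\cH_E\neq\cT_{E/Z}$. By Lemma~\ref{fibers}, $\cF$ is dicritical.
\end{proof}

\section{Non-dicritical singularities}

The next lemma is needed only when $X$ is not klt.

\begin{lemma}\label{ambient}
Suppose that $K_X$ and $K_\cF$ are $\bQ$-Cartier and that $a(E,\cF)>-1$ for every non-invariant divisor $E$ over $X$. Then $X$ is klt at the generic point of the center of every such divisor.
\end{lemma}
\begin{proof}
We may assume that $X$ is affine. Take the log canonical model of $X$ \cite[Theorem 1.1]{OX12}, followed by a $\bQ$-factorial dlt modification. We get a projective birational morphism $\pi\colon Y\to X$, with reduced exceptional divisor $B=\sum B_j$, such that $(Y,B)$ is dlt and $K_Y+B$ is $\pi$-nef. By the negativity lemma, $D=\pi^*K_X-K_Y\geq B$. We first show that the exceptional divisor
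\[G=K_{\cF_Y}+\sum\iota(B_j)B_j-\pi^*K_\cF=\sum\big(a(B_j,\cF)+\iota(B_j)\big)B_j\]
satisfies $G\leq0$.

Let $S$ be a component of a general fiber of some $B_j\to\pi(B_j)$, and let $C\subseteq S$ be a general complete intersection curve. By adjunction, $(K_Y+B)|_S=K_S+B_S$, where $(S,B_S)$ is log canonical and $K_S+B_S$ is nef. Near $C$, the pair $(Y,B)$ is locally a quotient of a log smooth pair by a cyclic group acting freely in codimension one. On the associated orbifold, $\Omega_Y(\log B)|_S$ is a successive extension of trivial bundles and of the orbifold cotangent bundle of $(S,B_S)$. The natural map
\[\Omega^r_Y(\log B)\to\cO\Big(K_{\cF_Y}+\sum\iota(B_j)B_j\Big)\]
is surjective at the generic points of $B$. So some exterior power of the orbifold cotangent bundle of $(S,B_S)$ maps non-trivially to the restriction of the target.

By \cite[Theorem 1.3]{CP19}, if a projective log smooth log canonical pair has pseudo-effective log canonical divisor, then all quotients of tensor powers of its orbifold cotangent bundle have non-negative degree on movable curves. Applying this to a log resolution of $(S,B_S)$ gives $G\cdot C\geq0$.

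Suppose that the positive part $G_+$ of $G$ is non-zero. Cut $X$ by $\dim\pi(G_+)$ general hyperplanes, and then cut $Y$ down to a surface by general very ample divisors. On this surface, $G_+$ is a non-zero exceptional divisor whose components are curves $C$ as above. Then $0\leq G\cdot G_+\leq G_+^2<0$, which is absurd. So $G\leq0$. By the hypothesis, all the $B_j$ are invariant, and $K_{\cF_Y}\leq\pi^*K_\cF$.

Run a $K_Y$-MMP over $X$ \cite{BCHM}. It ends with a $\bQ$-factorial klt model $\pi'\colon Y'\to X$. The transform $D'$ of $D$ is effective and invariant, and $-D'$ is $\pi'$-nef. As $K_{\cF_{Y'}}\leq\pi'^*K_\cF$, every non-invariant divisor $E$ satisfies $a(E,\cF_{Y'})>-1$. Apply Theorem~\ref{flat} on open subsets of $Y'$, with $m=0$ and $h$ a local equation of a multiple of $D'$. We find that the center of $E$ is not contained in $\on{Supp}D'$.

By \cite[Lemma 3.39]{KM98}, every fiber of $\pi'$ is contained in $\on{Supp}D'$ or is disjoint from it. So $\pi'$ is crepant over the generic point of $c_X(E)$, and $X$ is klt there.
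\end{proof}

\begin{theorem}\label{main}
Let $\cF$ be a foliation on a normal variety $X$ such that $K_X$ and $K_\cF$ are $\bQ$-Cartier. Then the following are equivalent:
\begin{enumerate}
\item $a(E,\cF)>-1$ for every non-invariant divisor $E$ over $X$.
\item $\cF$ is non-dicritical, and $X$ is klt at the generic point of the center of every non-invariant divisor over $X$.
\end{enumerate}
Moreover, if $\cF$ is non-dicritical, then $a(E,\cF)=a(E,X)$ for every non-invariant divisor $E$ over $X$.
\end{theorem}
\begin{proof}
The statements are local, so we may assume that $m\on{div}_X(\omega)+\on{div}_X(h)=0$ for some $m>0$ and $h\in\bK^*$. Then $\tau=h\,\omega^{\otimes m}$ has trivial divisor on $X$, and
\[\ord_E\tau=m\big(a(E,X)-a(E,\cF)\big).\]
If (1) holds, or if $\cF$ is non-dicritical, then Theorem~\ref{flat} shows that $\ord_E\tau=0$ for all non-invariant $E$. This proves the last assertion, and it shows that (2) implies (1).

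Assume (1), and let $E$ be a non-invariant divisor. By Lemma~\ref{ambient}, we may shrink $X$ around the generic point of $c_X(E)$ so that it is klt. It remains to show that $\dim c_X(E)\geq c$.

Let $X'$ be the normalization of $X$ in $\bK(h^{1/m})$. It is \'etale over $X$ in codimension one, so it is klt, and $\omega'=h^{1/m}\omega$ is a reflexive $c$-form on $X'$. Let $E'$ be a divisor over $X'$ lying over $E$. Since $E$ is non-invariant and $\ord_E\tau=0$, the pullback of $\omega'$ is regular at the generic point of $E'$ and restricts to a non-zero $c$-form on $E'$.

By \cite[Theorem 5.2]{Keb13}, reflexive forms can be pulled back along arbitrary morphisms between klt varieties. This pullback is compatible with composition and with the usual pullback over smooth loci. A dense open subset of $E'$ maps to $X'$ through the smooth locus of $Z'=c_{X'}(E')$. So $\omega'|_{E'}$ is the pullback of a $c$-form on this smooth locus. Hence $\dim c_X(E)=\dim Z'\geq c$.
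\end{proof}

\begin{corollary}\label{cor_main}
Let $X$ and $\cF$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item If $\cF$ is canonical, then it is non-dicritical.
\item If $X$ has canonical singularities, then $\cF$ is canonical if and only if it is log canonical and non-dicritical.
\item If $X$ is projective and $\cF$ is canonical, then the algebraic part of $\cF$ is induced by an almost holomorphic map.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) is contained in Theorem~\ref{main}. For (2), suppose that $\cF$ is log canonical and non-dicritical. Invariant divisors have non-negative discrepancy by log canonicity. Non-invariant divisors satisfy $a(E,\cF)=a(E,X)\geq0$.

For (3), write $\cF=g^{-1}\mathcal G$, where $g\colon X\dashrightarrow T$ is dominant, $T$ is projective, and $\mathcal G$ is purely transcendental. Let $\Gamma$ be the normalized graph of $g$. Suppose that a component of the exceptional locus of $\Gamma\to X$ dominates $T$, and let $E$ be a divisor over $\Gamma$ whose center is this component. Then $E$ is non-invariant, and $\cF_E$ is the pullback of $\mathcal G$. By (1) and Lemma~\ref{fibers}, the images in $T$ of the general fibers of $E\to c_X(E)$ are tangent to $\mathcal G$. These images have positive dimension and cover a dense open subset of $T$. This is a contradiction.
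\end{proof}

\appendix
\section{Appendix}

Wang calls a foliation non-dicritical if every exceptional divisor over $\on{Sing}(\cF)$ is invariant \cite[Definition 3.6]{Wan23}. Here $\on{Sing}(\cF)$ is the locus where the natural map $(\Omega_X^r\otimes\cO_X(-K_\cF))^{**}\to\cO_X$ is not surjective. Chang and Chen showed that this agrees with Definition~\ref{def_nd} for toric foliations on $\bQ$-factorial toric varieties, and asked whether it does in general \cite[Question 1.2]{CC23}. The answer is positive on smooth varieties and negative on singular ones.

\begin{proposition}
A foliation on a smooth variety is non-dicritical if and only if it is non-dicritical in the sense of Wang.
\end{proposition}
\begin{proof}
Locally, we may choose $\omega$ to be regular with zero locus $\on{Sing}(\cF)$. If $\cF$ is non-dicritical and $E$ is non-invariant, then $\ord_E\omega=0$ by Theorem~\ref{flat}. So the center of $E$ is not contained in $\on{Sing}(\cF)$.

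Conversely, suppose that no non-invariant divisor has its center in $\on{Sing}(\cF)$. Regular foliations are canonical \cite[Lemma 5.9]{Dru21}, so condition (1) of Theorem~\ref{main} holds.
\end{proof}

\begin{example}
Let $T=\{s\in\bA^1\mid s^3\neq-27\}$, and let $X\subseteq\bA^5\times T$ be defined by
\[G_s=x_1^3+\dots+x_5^3+s\,x_1x_2x_3.\]
The blow-up of $Z=\{0\}\times T$ resolves $X$, and its exceptional divisor $E$ has discrepancy $1$. So $X$ is terminal. Let $\cF=\cT_{X/T}$. Then $c=1$, and $K_\cF=K_X$ is Cartier. A divisor over $X$ is non-invariant if and only if it dominates $T$. Hence $\cF$ is non-dicritical and $E$ is non-invariant.

Under the isomorphism $(\Omega_X^4)^{**}\cong\cT_X(K_X)$, the map defining $\on{Sing}(\cF)$ is $\theta\mapsto\theta(s)$. Suppose that $\theta(s)$ is a unit at $(0,s_0)$. Applying $\theta$ to the equation of $X$ shows that $x_1x_2x_3$ lies in the Jacobian ideal of $G_{s_0}$. This is false for $s_0=0$. Since these ideals have constant Hilbert function, it is false for general $s_0$. Thus $Z\subseteq\on{Sing}(\cF)$, and $\cF$ is dicritical in the sense of Wang.
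\end{example}

\end{document}
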